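# Smooth classification of Fréchet manifolds modelled on spaces of smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s\cong C^\infty(S^1)$ be the space of rapidly decreasing sequences. We prove that every homotopy equivalence between paracompact smooth manifolds modelled on $s$ is homotopic to a diffeomorphism, and that every separable such manifold is diffeomorphic to an open subset of $s$. This extends the classification of Hilbert manifolds to manifolds of smooth maps and to diffeomorphism groups. For example, $\mathrm{Diff}(S^3)$ is diffeomorphic to $O(4)\times s$. We also show that both statements fail for some nuclear Fréchet model space.

## 1. Introduction

### The problem and previous results

A separable metrizable smooth manifold $M$ modelled on $\ell^2$ is diffeomorphic to $M\times\ell^2$ and to an open subset of $\ell^2$, and its homotopy type determines its diffeomorphism type. These theorems are due to Kuiper, Moulis, Burghelea–Kuiper and Eells–Elworthy [Ku, Mo, BK, EE]. Elworthy [El] extended them to a class of Banach manifolds, under hypotheses on the tangent bundles. The proofs depend on the inverse function theorem and on flows of vector fields.

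Smooth loop spaces, and diffeomorphism groups and embedding spaces of closed manifolds, are not Banach manifolds. They are modelled on the nuclear Fréchet space $s$, where both tools fail. Do the three theorems still hold? The best general results I know are the following.

* **Up to homeomorphism** they hold for all separable infinite-dimensional Fréchet model spaces, by Anderson–Schori [AS] and Henderson [He]. This is how homotopy types of diffeomorphism groups and related moduli spaces are converted into topological types, for instance in [HKMR, Fa].
* **Up to smooth homotopy equivalence** the classification follows from Kihara's work [Ki, Theorems 1.1 and 11.1, §11.4]. A paracompact manifold modelled on a nuclear Fréchet space has the smooth homotopy type of a cell complex. Every homotopy equivalence between such manifolds is homotopic to a smooth homotopy equivalence.

Neither result produces a diffeomorphism. To my knowledge, none of the three smooth theorems was known for manifolds modelled on $s$.

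### New results

Call a real Fréchet space $G$ *admissible* if it is separable and its topology is defined by Hilbert seminorms $|\cdot|_0\le|\cdot|_1\le\cdots$. Every nuclear Fréchet space is admissible. Put
$$s(G)=\Big\{z=(z_n)_{n\ge1}\in G^{\mathbb N}:\ \|z\|_k^2:=\sum_n n^{2k}|z_n|_k^2<\infty\ \text{ for all }k\Big\}.$$
This space is admissible, and Fourier series identify it with $C^\infty(S^1,G)$. The main case is $s=s(\mathbb R)$. By eigenfunction expansion, the space of smooth sections of any nonzero vector bundle over a closed connected manifold of positive dimension is isomorphic to $s$.

**Theorem A.** *Let $E=s(G)$ with $G\neq0$ admissible. Let $M$ and $N$ be paracompact Hausdorff smooth manifolds modelled on $E$.*

1. *The projection $M\times E\to M$ is homotopic to a diffeomorphism.*
2. *If $M$ is separable, it is diffeomorphic to an open subset of $E$.*
3. *Every homotopy equivalence $M\to N$ is homotopic to a diffeomorphism.*

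No tame structure, inverse limit structure or connection is assumed. The diffeomorphisms obtained are not claimed to be tame.

**Corollary B.**

1. *Diffeomorphism classes of separable paracompact manifolds modelled on $E$ correspond bijectively to homotopy types of countable CW complexes. All these manifolds are parallelizable.*
2. *For $K$ closed and $N$ without boundary, both connected and of finite positive dimension, the diffeomorphism type of $C^\infty(K,N)$ depends only on the homotopy types of $K$ and $N$.*
3. *$\mathrm{Diff}(S^3)$ is diffeomorphic to $O(4)\times s$.*
4. *Homotopy equivalent paracompact manifolds modelled on an arbitrary nuclear Fréchet space $G$ become diffeomorphic after multiplication by $s(G)$.*

Some hypothesis on the model space is necessary.

**Theorem C.** *There is a nuclear Fréchet model space for which statements 2 and 3 of Theorem A are false.*

### Method

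Kihara's key step [Ki, §§9, 11.1] is to cover an open set by convex sets and compare it with the nerve of the cover, using a smooth barycentric map and a smooth form of Segal's construction. We turn this comparison into a diffeomorphism. We thicken the nerve to an open subset of $s$, so that Segal's space becomes an open relation with convex fibres in both directions, as in Dowker's duality [Dow]. This classifies open sets up to a factor $E$ (§3).

In §§4–5 we embed $M\times E$ openly in $E$. The scheme follows Henderson's microbundle argument [He], with a smooth nonlinear version of the Dixmier–Douady contraction [DD]. Moving a coordinate off to infinity comes from [AS]. That such a motion can be smooth when derivatives may be lost is familiar from polyfold theory [HWZ].

In §6 we remove the factor $E$. A second use of barycentric maps presents $M$ by equations that are locally finite-dimensional, as in the layer structures of [EE, El]. As a result, only finite-dimensional implicit function and ODE theorems are needed.

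## 2. Conventions and two lemmas

Smooth means $C^\infty$ in the Michal–Bastiani sense. For Fréchet spaces this is equivalent to sending smooth curves to smooth curves [KM, GN]. Manifolds are Hausdorff, paracompact and modelled on admissible spaces. An *open embedding* is a diffeomorphism onto an open set. We use three standard facts.

**(F1)** Manifolds are metrizable, their components are second countable, and every open cover has a subordinate smooth partition of unity [KM, Theorem 16.10; Ki, §11.3].

**(F2)** The implicit function theorem for finitely many real unknowns holds with smooth dependence on Fréchet parameters. So do existence and uniqueness for ODEs in finite-dimensional spaces [GN, Chapter 2].

Call a map into a Fréchet space *locally finite-dimensional* if each point has a neighbourhood mapped into a finite-dimensional linear subspace. By (F2), a smooth locally finite-dimensional vector field has unique maximal integral curves, and its flow is smooth on an open domain.

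**(F3)** For a countable cover of an open subset $U$ of a Fréchet space by convex open subsets, with nerve $K$, the barycentric map $U\to|K|$ of any subordinate partition of unity is a homotopy equivalence [H2, §4G].

Reindexing sequences gives $E\times E\cong E\cong s(E)$. Since $G$ splits off a line, $E$ splits off a copy of $s$. Hence
$$E\cong E\times\mathbb R\cong E\times s\cong E\times E\cong s(E).\tag{2.1}$$

Fix a smooth nondecreasing function $\eta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$.

The first lemma is a fibrewise radial rescaling; compare [KM, 16.21].

**Lemma 2.1.** *Let $P$ be a manifold, $F$ an admissible space, and $O\subset P\times F$ an open set with nonempty convex fibres over $P$. Then $O$ contains the graph of a smooth locally finite-dimensional map $P\to F$. Moreover, $O$ is diffeomorphic to $P\times F$ over $P$.*

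*Proof.* Constant sections exist locally, and a partition of unity combines them into the required map. After a translation we may assume that $O$ contains the zero section.

Let $m(p,v)$ be the Minkowski functional of the fibre over $p$. It is upper semicontinuous on $P\times F$, and $O=\{m<1\}$. Thus $1/(1-m)$ is locally bounded on $O$, and there is a smooth function $g\ge1/(1-m)$ on $O$. Define
$$\Psi(p,v)=\Big(p,\ v\int_0^1g(p,av)\,da\Big).$$
For $u\in F$ and $0\le r<1/m(p,u)$ we have $\Psi(p,ru)=(p,I(r)u)$, where $I(r)=\int_0^rg(p,au)\,da$.

Since $g(p,au)\ge1/(1-a\,m(p,u))$, the function $I$ increases from $0$ to $\infty$ with positive derivative. Hence $\Psi:O\to P\times F$ is bijective. Its inverse is $(p,u)\mapsto(p,r(p,u)u)$, where $r(p,u)$ solves $I(r)=1$. This is smooth by (F2). ∎

**Lemma 2.2.** *Let $Y\times\mathbb R$ be an open submanifold of a manifold $X$. Let $C\subset Y$ be closed, and suppose that $D=C\times[1,\infty)$ is closed in $X$. Then there is a diffeomorphism $X\to X\setminus D$ that maps each line $\{y\}\times\mathbb R$ into itself and is the identity outside $Y\times\mathbb R$.*

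*Proof.* Choose an open set $O\supset D$ whose closure in $X$ lies in $Y\times\mathbb R$. By (F1) there is a smooth $\varepsilon:Y\to(0,\infty)$ with $\{y\}\times[1-\varepsilon(y),1]\subset O$ for $y\in C$. Rescaling each line about $1$, we may assume $C\times[0,\infty)\subset O$.

For $n\ge0$ choose open sets $Y_n\supset C$ with $\bigcap_nY_n=C$ and $Y_n\times[0,n+1]\subset O$. Choose smooth $\rho_n:Y\to[0,1]$ equal to $0$ on $C$ and to $1$ outside $Y_n$. Put
$$\chi(y,r)=\eta\Big(\sum_{n\ge0}\rho_n(y)\,\eta(r-n+1)\Big).$$
The sum is locally finite. The function $\chi$ is nondecreasing in $r$ and vanishes for $y\in C$. It equals $1$ if $y\notin Y_n$ and $r\ge n$.

Let $k_0:\mathbb R\to(-\infty,1)$ be a diffeomorphism with $k_0(r)\le r$ everywhere and $k_0(r)=r$ for $r\le0$. Set
$$k(y,r)=k_0(r)+\chi(y,r)\,(r-k_0(r)).$$
Then $\partial_rk>0$. For $y\in C$ we have $k(y,\cdot)=k_0$. For $y\notin C$ we have $k(y,r)=r$ when $|r|$ is large. By (F2), $(y,r)\mapsto(y,k(y,r))$ is a diffeomorphism of $Y\times\mathbb R$ onto $(Y\times\mathbb R)\setminus D$. It is the identity outside $O$, so it extends to $X$. ∎

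## 3. Thickened nerves

Call a continuous map $f:X\to Y$ of manifolds a *stable equivalence* if $f\times\mathrm{id}_E$ is homotopic to a diffeomorphism. Such maps are closed under homotopy, composition and homotopy inverses. By (2.1), it suffices to find a diffeomorphism $X\times F\to Y\times F'$, with $F,F'\in\{\mathbb R,s,E\}$, that induces the homotopy class of $f$.

The goal of this section is the following.

**Proposition 3.1.** *Every homotopy equivalence between open subsets of $E$ is a stable equivalence.*

Complexes are countable abstract simplicial complexes, not necessarily locally finite. Simplices are nonempty, and realizations carry the CW topology.

For $w\in s$ put
$$\ell(w)=\sum_{i\ge1}2^{-i}w_i,\qquad S(w)=\{i:w_i\ge1\}.$$
The set $S(w)$ is finite, and $S(w')\subset S(w)$ for $w'$ near $w$. If $\ell(w)>1$, then some $w_i>1$. For a complex $K$ with vertices in $\mathbb N$, define the open set
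$$\mathcal N(K)=\{w\in s:\ \ell(w)>1,\ S(w)\in K\}.$$
Define $\iota:|K|\to\mathcal N(K)$ in barycentric coordinates by $\iota((t_i))=(2^{i+1}t_i)$. Both constructions are compatible with passing to subcomplexes.

**Lemma 3.2.** *Let $U\subset E$ be the union of nonempty convex open sets $U_i$, indexed by a subset of $\mathbb N$. Let $K$ be the nerve and $\beta:U\to|K|$ a barycentric map. Then $\iota\beta:U\to\mathcal N(K)$ is a stable equivalence.*

*Proof.* Put $U_i=\emptyset$ for the unused indices. Consider the open set
$$R=\{(x,w)\in U\times\mathcal N(K):\ x\in U_i\text{ for all }i\in S(w)\}.$$
Its fibre over $w$ is the nonempty convex set $\bigcap_{i\in S(w)}U_i$. Its fibre over $x$ is
$$\{w\in s:\ \ell(w)>1,\ \ w_i<1\text{ whenever }x\notin U_i\},$$
which is convex and contains $\iota\beta(x)$.

Applying Lemma 2.1 to both projections gives $U\times s\cong R\cong\mathcal N(K)\times E$. The section $x\mapsto(x,\iota\beta(x))$ of $R\to U$ identifies the induced homotopy class. ∎

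An *elementary expansion* is an inclusion of complexes that adds exactly two simplices, of the form $\sigma$ and $\sigma\cup\{u\}$. Write $K\nearrow Z$ if $Z$ is the union of a sequence $K=K_0\subset K_1\subset\cdots$ of elementary expansions. The inclusion $|K|\to|Z|$ is then a homotopy equivalence.

**Lemma 3.3.** *If $K\nearrow Z$ and the vertices of $Z$ lie in $\mathbb N$, then $\mathcal N(K)\hookrightarrow\mathcal N(Z)$ is a stable equivalence.*

*Proof.* Consider the open telescope
$$T=\bigcup_{n\ge0}\mathcal N(K_n)\times(n,\infty).$$
Its fibres over $\mathcal N(Z)$ are half-lines. By Lemma 2.1, $T\cong\mathcal N(Z)\times\mathbb R$ over $\mathcal N(Z)$.

We claim that the other projection $t:T\to(0,\infty)$ is a trivial bundle over each $J=(n,n+2)$. Suppose $K_{n+1}$ is obtained from $K_n$ by adding $\sigma$ and $\sigma\cup\{u\}$. Then $T|_J=X\setminus D$, where $X=\mathcal N(K_{n+1})\times J$ and $D$ is the closed subset
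$$D=\{(w,t)\in X:\ \sigma\subset S(w)\subset\sigma\cup\{u\},\ t\le n+1\}.$$

Pick $v\in\sigma$ and put $d=e_v-2^{u-v}e_u$, where $e_i$ are the unit vectors. Since $\ell(d)=0$, the open set
$$O=\{w:\ \ell(w)>1,\ S(w)\subset\sigma\cup\{u\}\}$$
is invariant under translation along $d$. Writing $w=y+w_vd$ identifies $O\times J$ with $Y\times\mathbb R$, where $Y=\{y\in O:y_v=0\}\times J$. In these coordinates $D=C\times[1,\infty)$, with
$$C=\{(y,t)\in Y:\ y_i\ge1\text{ for }i\in\sigma\setminus\{v\},\ t\le n+1\}.$$
Lemma 2.2 gives a diffeomorphism $X\to T|_J$ over $J$, which proves the claim.

These trivializations can be joined successively. Suppose one is given over $(0,n+1)$, and let $g_t$, for $n<t<n+1$, be its transition function to the one over $(n,n+2)$. Correct the latter by $g_{b(t)}$, where $b:(n,n+2)\to(n,n+1)$ is smooth and $b(t)=t$ for $t\le n+\frac12$. This gives a trivialization over $(0,n+2)$ that is unchanged over $(0,n+\frac12)$.

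Hence $T\cong\mathcal N(K)\times(0,\infty)$, by a diffeomorphism that we may take to be the identity on the fibre $t=\frac12$. Comparing the two descriptions of $T$ proves the lemma. ∎

**Lemma 3.4.** *Let $f:|K|\to|L|$ be a homotopy equivalence of nonempty countable complexes. There is a complex $Z$ containing copies of $K$ and $L$ such that $K\nearrow Z$, $L\nearrow Z$, and the inclusions satisfy $i_K\simeq i_Lf$.*

*Proof.* A finite complex is *collapsible* if it arises from a vertex by finitely many elementary expansions. Finite cones are collapsible. Attaching a cone $v*D$, with $v$ a new vertex, along a collapsible subcomplex $D$ is a finite sequence of elementary expansions: join $v$ to the successive steps that build $D$. We also use two classical theorems.

* A stellar subdivision of a collapsible complex is collapsible [Wh].
* A continuous map between finite complexes that is simplicial on a subcomplex $Q$ is homotopic rel $Q$ to a simplicial map on an iterated barycentric subdivision relative to $Q$ [Ze]. Such a subdivision is a sequence of stellar subdivisions that leave $Q$ unchanged.

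Call a nonempty complex $Z$ *saturated* if it has the following property. For every finite vertex set $S$ and every collapsible subcomplex $D$ with vertices in $S$, there is a vertex $v\notin S$ such that
$$\sigma\cup\{v\}\in Z\iff\sigma\in D\qquad(\emptyset\ne\sigma\subset S).\tag{3.1}$$

Every nonempty countable complex expands to a saturated one. Attach cones one at a time, so that every finite collapsible subcomplex that ever appears is coned infinitely often. Then (3.1) holds for any cone vertex over $D$ added after all vertices of $S$.

It therefore suffices to show that a homotopy equivalence between saturated complexes is homotopic to a simplicial isomorphism. We use a back-and-forth argument. A *full embedding* is an isomorphism onto a full (that is, induced) subcomplex.

*Extension claim.* Let $Z$ be saturated, and let $P$ be a full subcomplex of a finite complex $P'$. If $g:|P'|\to|Z|$ restricts to a full embedding of $P$, then $g$ is homotopic rel $P$ to a full embedding of $P'$.

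First suppose that $g$ is simplicial. Given a vertex $a\notin P$, let $S$ be the image of the vertex set of $P'$, and let $D$ be the image of the closed star of $a$. This is a cone. Choose $v$ as in (3.1) and redefine $g(a)=v$. The new map is simplicial. It is linearly homotopic to the old one rel $P$, because for $a\in\sigma\in P'$ the simplex $g(\sigma)\cup\{v\}$ contains both images of $\sigma$.

Do this once for each vertex outside $P$. The result is injective on vertices. Now do it a second time for each such vertex. Call a vertex set $\sigma$ *bad* if $g(\sigma)\in Z$ but $\sigma\notin P'$. By injectivity and (3.1), after $a$ has been treated in the second round no bad set contains $a$. Sets not containing $a$ are unaffected. At the end every bad set has all its vertices in $P$, so there are none. This proves the simplicial case.

In general, by induction and homotopy extension, we may assume that $P'=P\cup(a*Q)$, where $Q\subset P$ is the link of a single new vertex $a$. By the two quoted theorems, after a homotopy rel $P$ the map $g$ is simplicial on $P\cup D$, for a collapsible subdivision $D$ of $a*Q$ that leaves $Q$ unchanged. The subcomplex $Q$ is full in $D$, so $P$ is full in $P\cup D$. By the simplicial case we may assume that $g$ is a full embedding of $P\cup D$.

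Apply (3.1) to $g(D)$ and the vertex set of $g(P\cup D)$, obtaining $v$. Extending $g|_P$ by $a\mapsto v$ gives a full embedding of $P'$. On $|a*Q|$, this map and $g$ both take values in the contractible complex $v*g(D)$, and they agree on $|Q|$. So they are homotopic rel $P$. This proves the claim.

Now let $f:|Z|\to|Z'|$ be a homotopy equivalence of saturated complexes. Suppose it restricts to an isomorphism between finite full subcomplexes $P$ and $f(P)$, starting with $P=\emptyset$. By the claim and homotopy extension, a homotopy rel $P$ enlarges $P$ to include any given vertex of $Z$.

To include a given vertex of $Z'$, let $P''$ be the full subcomplex spanned by it and $f(P)$. Choose a homotopy inverse $g$ of $f$ relative to $P\cong f(P)$ [H2, Proposition 0.19]. Deform $g|_{P''}$ rel $f(P)$ to a full embedding $j$. Then $fj$ is homotopic rel $f(P)$ to the inclusion. So $f$ can be deformed rel $P$ to equal $j^{-1}$ on $j(P'')$.

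Alternate these steps so as to exhaust both vertex sets. The homotopies are eventually stationary on each finite subcomplex. They therefore concatenate to a homotopy from $f$ to an isomorphism. ∎

*Proof of Proposition 3.1.* Let $f:U\to V$ be a homotopy equivalence of nonempty open sets. Choose countable convex open covers, with nerves $K,L$ and barycentric maps $\beta_U,\beta_V$. By (F3) and Lemma 3.4, there is a common expansion $Z$ with $i_K\beta_U\simeq i_L\beta_Vf$.

Number the vertices of $Z$, and index the two covers accordingly. By Lemmas 3.2 and 3.3, both $\iota i_K\beta_U:U\to\mathcal N(Z)$ and $\iota i_L\beta_V:V\to\mathcal N(Z)$ are stable equivalences. Hence so is $f$. ∎

## 4. Moving a coordinate to infinity

By (2.1), from now on we may write $E=s(G)$ with $G$ itself isomorphic to $E$. Fix an isomorphism $\theta:G\to E$.

For $0<\tau<1$ put $t=1/\tau$, $n=\lfloor t\rfloor$ and $\alpha=\frac\pi2\eta(t-n)$. Define
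$$A_\tau z=(z_1,\dots,z_{n-1},\ \sin\alpha\,z_n+\cos\alpha\,z_{n+1},\ z_{n+2},\dots),$$
$$B_\tau z=(-1)^n(\cos\alpha\,z_n-\sin\alpha\,z_{n+1}).$$
When $t$ is near an integer $m$, on either side, $A_\tau$ deletes $z_m$ and $B_\tau z=(-1)^mz_m$. So these maps are jointly smooth in $(z,\tau)$.

The map $(A_\tau,B_\tau):E\to E\times G$ is an isomorphism. Write its inverse as $(x,u)\mapsto A_\tau^*x+B_\tau^*u$. With $v=(-1)^nu$,
$$A_\tau^*x+B_\tau^*u=(x_1,\dots,x_{n-1},\ \sin\alpha\,x_n+\cos\alpha\,v,\ \cos\alpha\,x_n-\sin\alpha\,v,\ x_{n+1},\dots).\tag{4.1}$$
For $\tau\le0$ put $A_\tau=A_\tau^*=1$, $B_\tau=0$ and $B_\tau^*=0$.

**Lemma 4.1.**

(a) *The maps $A_\tau z$, $A_\tau^*z$ and $B_\tau z$ are smooth on $E\times(-\infty,1)$.*

(b) *Let $P$ be a manifold. If $\Phi$ is a smooth $G$-valued map on an open subset of $P\times(-\infty,1)$ that vanishes for $\tau\le0$, then $B_\tau^*\Phi(p,\tau)$ is smooth.*

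(c) *For each $k$ there is $c_k>1$ such that every curve $z(\tau)=A_\tau^*x+e^{-1/\tau}B_\tau^*u$ satisfies*
$$\frac d{d\tau}\|z(\tau)\|_k^2\ge-c_k\|z(\tau)\|_k^2\qquad(0<\tau<1/c_k).$$

*Proof.* Let $L_\tau$ be $A_\tau-1$, $A_\tau^*-1$ or $B_\tau$. It involves only the coordinates of index at least $n$, and raises indices by at most one. Hence, for all $j,k,N$, there is $C$ with
$$\|\partial_\tau^jL_\tau z\|_k\le C\tau^N\|z\|_{k+N+2j},\qquad\|\partial_\tau^jB_\tau^*u\|_k\le C\tau^{-k-2j}|u|_k.$$
For $L_\tau=B_\tau$ the seminorm on the left is $|\cdot|_k$.

To test smoothness we may let $z$, or $p$, run along a smooth curve. In (b), Taylor's theorem shows that all partial derivatives of $\Phi$ are locally $O(\tau^N)$ for every $N$. So all partial derivatives of $L_\tau z$ and of $B_\tau^*\Phi$ tend to zero locally uniformly as $\tau\downarrow0$. Their extensions by zero are therefore smooth. This proves (a) and (b).

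For (c), use the variable $t\in[n,n+1]$. Write $|\cdot|=|\cdot|_k$ and $v=(-1)^ne^{-t}u$. By (4.1), up to a term independent of $t$,
$$\|z\|_k^2=n^{2k}\big(|x_n|^2+|v|^2\big)+\delta\,|\cos\alpha\,x_n-\sin\alpha\,v|^2,$$
where $0\le\delta=(n+1)^{2k}-n^{2k}\le4^kn^{2k-1}$.

The function $\cos^2\alpha$ is nonincreasing in $t$, and $dv/dt=-v$. So there is a constant $c$, depending only on $k$ and $\eta$, with
$$\frac d{dt}\|z\|_k^2\le n^{2k}\Big(-2|v|^2+\frac cn\big(|x_n||v|+|v|^2\big)\Big).$$
For $n\ge c$ the right side is at most $\frac{c^2}{4n^2}n^{2k}|x_n|^2\le c^2t^{-2}\|z\|_k^2$. Since $d/d\tau=-t^2\,d/dt$, this proves (c). ∎

## 5. An open embedding of $M\times E$

In §§5–6, $M$ is a separable manifold modelled on $E$.

A *chart family* over an open set $V\subset M$ is a smooth map $\lambda:\mathcal O\to E$, written $\lambda_x(y)$, with the following properties. Its domain $\mathcal O\subset V\times M$ is an open neighbourhood of the diagonal of $V$. It satisfies $\lambda_x(x)=0$. The map $(x,y)\mapsto(x,\lambda_x(y))$ is an open embedding into $V\times E$.

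**Lemma 5.1.** *There is a chart family over all of $M$.*

*Proof. Gluing.* Suppose chart families $\lambda^j$ over open sets $V_j$ agree near the diagonal over the overlaps. Choose a locally finite closed shrinking $C_j\subset V_j$ of this cover of $\bigcup V_j$. Keep those $(x,y)$ such that all $\lambda^j$ with $x\in C_j$ are defined and agree near $(x,y)$. This set is open and contains the diagonal. The resulting map $(x,y)\mapsto(x,\lambda_x(y))$ is a local diffeomorphism and is injective on each fibre. So we obtain a chart family over $\bigcup V_j$.

*Deforming a change of charts to the identity.* For $r\in\mathbb R$ put $\tau=r(1-r)$ and $\varphi=\frac\pi2\eta(r)$. Define operators on $E$ by
$$a_r=\cos\varphi\,A_\tau+\sin\varphi\,\theta B_\tau,\qquad b_r=\cos\varphi\,A_\tau^*+\sin\varphi\,B_\tau^*\theta^{-1}.$$
Then $a_0=b_0=1$. We have $a_rb_r=1$ for $r<1$, and $a_r=b_r=0$ for $r\ge1$.

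Let $(x,z)\mapsto(x,g_x(z))$ be a diffeomorphism between open neighbourhoods $O,O'$ of $V\times0$ in $V\times E$, with $g_x(0)=0$. On the open set where $(x,a_rz)\in O$, put
$$g_x^r(z)=z+b_r\big(g_x(a_rz)-a_rz\big).$$
This is smooth in $(x,r,z)$ by Lemma 4.1(a), together with Lemma 4.1(b) near $r=1$.

The identity $a_rg_x^r(z)=g_x(a_rz)$ shows that its inverse is obtained by applying the same formula to $g^{-1}$. Thus $g^r$ is a smooth family of diffeomorphisms near the zero section, with smooth inverses. It satisfies $g_x^r(0)=0$, $g^0=g$ and $g^1=\mathrm{id}$.

*Induction.* A chart $u$ with domain $V'$ gives the chart family $\lambda'_x(y)=u(y)-u(x)$. Suppose $\lambda$ is a chart family over $V$. Near the diagonal over $V\cap V'$, write $\lambda_x=g_x\lambda'_x$. Choose a smooth $\chi:V\cup V'\to[0,1]$ equal to $0$ near $V\setminus V'$ and to $1$ near $V'\setminus V$.

The family $g_x^{\chi(x)}\lambda'_x$ glues with $\lambda$ near $V\setminus V'$ and with $\lambda'$ near $V'\setminus V$. We obtain a chart family over $V\cup V'$ whose germ along the diagonal is unchanged outside $V'$.

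Apply this successively to a countable locally finite cover by chart domains. The germs stabilize locally, and a final gluing finishes the proof. ∎

Put $F=s(\mathbb R\times E)$, which is isomorphic to $E$. The next lemma is a smooth version of the classical argument that a manifold is a neighbourhood retract.

**Lemma 5.2.** *There are an open set $W\subset F$ and smooth maps $i:M\to W$ and $r:W\to M$ with $ri=\mathrm{id}$.*

*Proof.* By Lemma 2.1 with $P$ a point, $M$ is covered by charts $u_n:U_n\to E$ that are onto $E$. Choose smooth $\psi_n:M\to[0,1]$ with locally finite supports contained in $U_n$, such that $\max_n\psi_n=1$ everywhere. Put
$$i(y)=\big(\psi_n(y),\ \psi_n(y)u_n(y)\big)_{n\ge1}.$$

Write points of $F$ as $w=(a_n,b_n)_n$. Starting from $W_0=\emptyset$, let $W_n$ be the union of the following three open sets, and define $r_n:W_n\to M$ as indicated.

* On $\{w\in W_{n-1}:a_n<\frac13\}$, put $r_n=r_{n-1}$.
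* On $\{w\in F:a_n>\frac23\}$, put $r_n(w)=u_n^{-1}(b_n/a_n)$.
* On $\{w\in W_{n-1}:a_n>0,\ r_{n-1}(w)\in U_n\}$, put
$$r_n(w)=u_n^{-1}\Big(\big(1-\eta(a_n)\big)\,u_n(r_{n-1}(w))+\eta(a_n)\,b_n/a_n\Big).$$

The formulas agree on overlaps. By induction, $r_n(i(y))=y$ whenever $i(y)\in W_n$. Also by induction, $i(y)\in W_n$ as soon as $\psi_l(y)=1$ for some $l\le n$.

The sets $\{w\in W_n:a_l<\frac13\text{ for all }l>n\}$ are open and increasing, and the maps $r_n$ are compatible on them. Let $W$ be their union and $r$ the resulting map. ∎

**Proposition 5.3.** *There are an open set $\Omega_0\subset F\times M$ with nonempty convex fibres over $M$, and an open embedding $\Lambda:\Omega_0\to F\times E$ that preserves the $F$-coordinate. In particular, $M\times E$ is diffeomorphic to an open subset of $E$.*

*Proof.* Let $\lambda:\mathcal O\to E$ be a chart family over $M$. The formula
$$\Lambda(w,y)=\big(w,\lambda_{r(w)}(y)\big)$$
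defines an open embedding of $\{(w,y)\in W\times M:(r(w),y)\in\mathcal O\}$. This open set contains every point $(i(y),y)$.

Choose a locally finite closed cover $\{C_j\}$ of $M$ and convex open zero-neighbourhoods $O_j\subset F$ such that this set contains $(i(y)+O_j)\times\{y\}$ for $y\in C_j$. Take
$$\Omega_0=\{(w,y):\ w-i(y)\in O_j\text{ whenever }y\in C_j\}.$$
The last assertion follows from Lemma 2.1 and (2.1). ∎

## 6. Stability

**Proposition 6.1.** *There is a diffeomorphism $\Phi:M\to M\times G$ with $\mathrm{pr}_M\Phi\simeq\mathrm{id}$.*

The idea is to build a family $\mathcal M$ whose fibre is $M$ at $\tau=0$ and $M\times G$ at each $\tau>0$. It carries two flows. The trajectories of the first that leave $\tau=0$ are indexed by $M$, and the trajectories of the second are indexed by $M\times G$. We construct a common cross-section.

*Proof.* **Step 1: the family.** Let $\Omega=\Lambda(\Omega_0)$ and $\pi=\mathrm{pr}_M\Lambda^{-1}:\Omega\to M$. By Lemma 2.1, choose a smooth locally finite-dimensional map $\phi:M\to F$ with $(\phi(y),y)\in\Omega_0$ for all $y$. Put $j(y)=\Lambda(\phi(y),y)$. Then $\pi j=\mathrm{id}$ and
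$$M':=j(M)=\{(w,z)\in\Omega:\ w=\phi(\pi(w,z))\}.$$

On $F\times E\times(-\infty,1)$ define $\Pi(w,z,\tau)=(w,A_\tau z)$. On the open set $\Pi^{-1}(\Omega)$ define the smooth map
$$\zeta(w,z,\tau)=w-\phi\pi\Pi(w,z,\tau).$$
Put $\mathcal M=\zeta^{-1}(0)=\Pi^{-1}(M')$. Its slice at $\tau=0$ is $M'\times0$.

**Step 2: two vector fields.** Let $p\in M'$. Near $(p,0)$, the map $\phi\pi\Pi$ takes values in a finite-dimensional subspace $L\subset F$. Let $L'$ be the image of $L\times0$ under the derivative of $\Lambda$ at $\Lambda^{-1}(p)$. It is a finite-dimensional subspace of $L\times E$.

Near $(p,0)$ we have $d\zeta(L')\subset L$ and $\partial_\tau\zeta\in L$. Since $\zeta(\Lambda(w,y),0)=w-\phi(y)$, the map $d\zeta:L'\to L$ is an isomorphism at $(p,0)$, and hence nearby. So the vector field
$$\partial_\tau-(d\zeta|_{L'})^{-1}\partial_\tau\zeta$$
is defined near $(p,0)$ and annihilates $\zeta$.

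Patch these fields by a partition of unity. We obtain a smooth locally finite-dimensional vector field $X$ on an open neighbourhood $\mathcal U\subset\Pi^{-1}(\Omega)$ of $M'\times0$, with $X\tau=1$ and $X\zeta=0$. Its flow preserves $\mathcal M$. We parametrize its trajectories by $\tau$.

Next consider the diffeomorphism
$$\Gamma:F\times E\times G\times(0,1)\to F\times E\times(0,1),\qquad\Gamma(w,x,u,\tau)=\big(w,\ A_\tau^*x+e^{-1/\tau}B_\tau^*u,\ \tau\big).$$
It maps $M'\times G\times(0,1)$ onto $\mathcal M\cap\{\tau>0\}$. Put $X'=\Gamma_*\partial_\tau$. By Lemma 4.1(a) and (b), $\Gamma(p,u,\tau)\to(p,0)$ as $\tau\downarrow0$.

**Step 3: a function that decreases along both fields.** On $F\times E$ put $q_k(w,z)=\|w\|_k^2+\|z\|_k^2$. Finitely supported sequences are dense in $E=s(G)$, and $M'$ is Lindelöf. So we can cover $M'$ by balls $\{p:q_{k_i}(p-p_i)<\varepsilon_i\}$, for $i\ge1$, with two properties.

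* In the centre $p_i=(w_i,z_i)$, the sequence $z_i\in E$ is finitely supported.
* For some $\delta_i>0$, the set $\{q_{k_i}(p-p_i)\le\varepsilon_i\}\times[0,\delta_i]$ lies in $\mathcal U$, and $X$ maps it into a bounded subset of a finite-dimensional subspace.

For constants $C_i>0$ put
$$h_i(p,\tau)=\varepsilon_i-q_{k_i}(p-p_i)-C_i\tau,\qquad\Delta_i=\{h_i\ge0,\ \tau\ge0\}.$$
Each $\Delta_i$ is closed in $F\times E\times\mathbb R$. For $C_i$ large, the following hold.

1. On $\Delta_i$ we have $\tau<\min(\delta_i,2^{-i})$.
2. On $\Delta_i$ we have $Xh_i<0$.
3. On $\Delta_i\cap\{\tau>0\}$ we have $X'h_i<0$.

The first follows from $\tau\le\varepsilon_i/C_i$. The second follows from the bound on $X$ and the Cauchy–Schwarz inequality.

For the third, note that $A_\tau^*z_i=z_i$ for small $\tau$. Along an $X'$-trajectory, $w$ is constant and $z(\tau)-z_i$ is then a curve of the form in Lemma 4.1(c). Hence $X'h_i\le c_{k_i}\varepsilon_i-C_i$ on $\Delta_i\cap\{\tau>0\}$ once $C_i$ is large.

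Let $\kappa(a)=e^{-1/a}$ for $a>0$, and $\kappa(a)=0$ for $a\le0$. On $\{0<\tau<1\}$ define
$$H=\sum_i\kappa(h_i)-\tau.$$
By property 1 the sum is locally finite, so $H$ is smooth, and $H<0$ for $\tau\ge\frac12$. By properties 2 and 3,
$$XH\le-1,\qquad X'H\le-1\tag{6.1}$$
wherever these expressions are defined. Along any curve in $\{\tau>0\}$ that tends to a point of $M'\times0$, some $h_i$ has a positive limit. So $H>0$ near the end of such a curve.

Put $\Sigma=\mathcal M\cap\{0<\tau<1,\ H=0\}$.

**Step 4: $\Sigma$ is a common cross-section.** For $(p,u)\in M'\times G$, the function $H(\Gamma(p,u,\tau))$ is positive for small $\tau$ and negative for $\tau\ge\frac12$. By (6.1) it has exactly one zero. This gives a bijection $M\times G\to\Sigma$.

For $X$ we need the following observation. Suppose a trajectory stays in a finite union of the sets $\Delta_i$ on a half-open time interval. Then its velocity is bounded in a finite-dimensional subspace, so it converges at the open end. The limit lies in that closed union, and hence in $\mathcal U$. So the trajectory extends past that end.

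Let $\gamma_p:[0,T)\to\mathcal M$ be the maximal forward $X$-trajectory from $(p,0)$, with $p\in M'$. Initially $H>0$ along it. Suppose $H$ stayed positive. Then for $\tau\ge T/2$ the trajectory would lie in the union of the finitely many $\Delta_i$ with $2^{-i}>T/2$. By the observation this contradicts maximality. So $\gamma_p$ meets $\Sigma$, and by (6.1) it does so exactly once.

Conversely, at any point of $\Sigma$ some $h_i$ is positive, so the point lies in $\Delta_i\subset\mathcal U$. By property 2, its backward $X$-trajectory stays in $\Delta_i$ while $\tau\ge0$. By the observation it reaches $\tau=0$, necessarily at a point of $M'\times0$. So following $X$ gives a bijection $M\to\Sigma$.

**Step 5: smoothness.** Let $\Phi:M\to\Sigma\to M\times G$ be the composite bijection. By (6.1) and (F2), the two hitting times $\tau_1(y)$ and $\tau_2(y,u)$ are smooth functions on $M$ and on $M\times G$.

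To compute $\Phi(y)$, flow $(j(y),0)$ along $X$ for time $\tau_1(y)$, apply $\Gamma^{-1}$ to obtain $(p,u,\tau)$, and take $(\pi(p),u)$. To compute $\Phi^{-1}(y,u)$, flow $\Gamma(j(y),u,\tau_2)$ along $X$ for time $-\tau_2$, and apply $\pi\Pi$. Both are composites of smooth maps defined on open sets. So $\Phi$ is a diffeomorphism.

Finally, $(y,a)\mapsto\pi\Pi\big(\gamma_{j(y)}(a\tau_1(y))\big)$, for $0\le a\le1$, is a homotopy from the identity to $\mathrm{pr}_M\Phi$. ∎

## 7. Proofs of the main results

*Proof of Theorem A.* For statements 1 and 3 we may treat components separately, so assume the manifolds are separable.

Since $G\cong E$, Proposition 6.1 gives a diffeomorphism $\Phi_M:M\to M\times E$ with $\mathrm{pr}_M\Phi_M\simeq\mathrm{id}$. Then $\Phi_M^{-1}\simeq\mathrm{pr}_M$, which proves statement 1. Statement 2 follows from this and Proposition 5.3.

Let $f:M\to N$ be a homotopy equivalence. By statement 2 and Proposition 3.1, $f\times\mathrm{id}_E$ is homotopic to a diffeomorphism $\Psi$. Then $\Phi_N^{-1}\Psi\Phi_M$ is a diffeomorphism homotopic to $f$. ∎

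*Proof of Corollary B.* (1) Open subsets of $E$ are parallelizable, and by (F3) they have the homotopy types of countable complexes. In view of Theorem A, it remains to realize each countable simplicial complex $K$. The manifold $\mathcal N(K)\times E$ does this.

Indeed, normalizing the numbers $\max(w_i-1,0)$ defines a continuous map $\rho:\mathcal N(K)\to|K|$. The map $\rho\iota$ preserves every closed simplex, and the segment from $w$ to $\iota\rho(w)$ lies in $\mathcal N(K)$. So $\iota$ is a homotopy equivalence.

(2) and (3) These mapping spaces and diffeomorphism groups are paracompact [Ki, §11.4] and modelled on $s$. Homotopy equivalences of finite-dimensional manifolds can be made smooth, together with their homotopies. They therefore induce homotopy equivalences of smooth mapping spaces. Also, $\mathrm{Diff}(S^3)\simeq O(4)$ by Hatcher's theorem [H1]. Now apply Theorem A.

(4) Use $G\times s(G)\cong s(G)$ and Theorem A. The case $G=0$ is trivial. ∎

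*Proof of Theorem C.* We use an orientation obstruction, in the spirit of Douady's Banach space with disconnected linear group [Dou]. Let
$$E_0=\Big\{x\in\mathbb R^{\mathbb N}:\ |x|_k:=\sum_n|x_n|\,e^{k\cdot n!}<\infty\text{ for all }k\ge0\Big\}.$$
This Fréchet space is nuclear because $\sum_ne^{-n!}<\infty$. Let $M_\pm$ be its quotient by the action of $\mathbb Z$ generated by
$$(x_1,x_2,x_3,\dots)\mapsto(x_1+1,\pm x_2,x_3,\dots).$$
Both quotients are separable metrizable manifolds modelled on $E_0$ and homotopy equivalent to a circle. The manifold $M_+$ is parallelizable, as is every open subset of $E_0$. It suffices to show that $M_-$ is not.

A trivialization of $TM_-$ along the image of the segment $[0,e_1]$ would give automorphisms $T_t$ of $E_0$, for $0\le t\le1$. We may normalize them so that $T_0=1$, and then $T_1$ is the reflection in the second coordinate. Both $T_tx$ and $T_t^{-1}x$ are jointly continuous. By compactness of $[0,1]$, there are $m,m',C$ such that for all $t$ and $x$,
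$$|T_t^{-1}x|_0\le C|x|_m,\qquad|T_tx|_{m+1}\le C|x|_{m'}.$$

Let $P_n$ be the projection onto the span $\mathbb R^n$ of the first $n$ unit vectors. If $x\in\mathbb R^n$ and $P_nT_tx=0$, then
$$|x|_0\le C|T_tx|_m\le Ce^{-(n+1)!}|T_tx|_{m+1}\le C^2e^{m'\cdot n!-(n+1)!}|x|_0.$$
For large $n$ this forces $x=0$. So the continuous function $\det(P_nT_t|_{\mathbb R^n})$ never vanishes. But it equals $1$ at $t=0$ and $-1$ at $t=1$, a contradiction. ∎

## References

[AS] R. D. Anderson and R. Schori, *Factors of infinite-dimensional manifolds*, Trans. Amer. Math. Soc. 142 (1969), 315–330.

[BK] D. Burghelea and N. H. Kuiper, *Hilbert manifolds*, Ann. of Math. 90 (1969), 379–417.

[DD] J. Dixmier and A. Douady, *Champs continus d'espaces hilbertiens et de C\*-algèbres*, Bull. Soc. Math. France 91 (1963), 227–284.

[Dou] A. Douady, *Un espace de Banach dont le groupe linéaire n'est pas connexe*, Indag. Math. 27 (1965), 787–789.

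[Dow] C. H. Dowker, *Homology groups of relations*, Ann. of Math. 56 (1952), 84–95.

[EE] J. Eells and K. D. Elworthy, *Open embeddings of certain Banach manifolds*, Ann. of Math. 91 (1970), 465–485.

[El] K. D. Elworthy, *Embeddings, isotopy and stability of Banach manifolds*, Compositio Math. 24 (1972), 175–226.

[Fa] Z. Fang, *On topology of the infinite-dimensional space of fibrations*, arXiv:2508.14038.

[GN] H. Glöckner and K.-H. Neeb, *Infinite-Dimensional Lie Groups*, arXiv:2602.12362.

[H1] A. Hatcher, *A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$*, Ann. of Math. 117 (1983), 553–607.

[H2] A. Hatcher, *Algebraic Topology*, Cambridge University Press, 2002.

[He] D. W. Henderson, *Infinite-dimensional manifolds are open subsets of Hilbert space*, Topology 9 (1970), 25–33.

[HKMR] S. Hong, J. Kalliongis, D. McCullough and J. H. Rubinstein, *Diffeomorphisms of Elliptic 3-Manifolds*, Lecture Notes in Math. 2055, Springer, 2012.

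[HWZ] H. Hofer, K. Wysocki and E. Zehnder, *A general Fredholm theory I: a splicing-based differential geometry*, J. Eur. Math. Soc. 9 (2007), 841–876.

[Ki] H. Kihara, *Smooth homotopy of infinite-dimensional $C^\infty$-manifolds*, Mem. Amer. Math. Soc. 289 (2023), no. 1436; arXiv:2002.03618.

[KM] A. Kriegl and P. W. Michor, *The Convenient Setting of Global Analysis*, Amer. Math. Soc., 1997.

[Ku] N. H. Kuiper, *The homotopy type of the unitary group of Hilbert space*, Topology 3 (1965), 19–30.

[Mo] N. Moulis, *Sur les variétés hilbertiennes et les fonctions non dégénérées*, Indag. Math. 30 (1968), 497–511.

[Wh] J. H. C. Whitehead, *Simplicial spaces, nuclei and m-groups*, Proc. London Math. Soc. 45 (1939), 243–327.

[Ze] E. C. Zeeman, *Relative simplicial approximation*, Proc. Cambridge Philos. Soc. 60 (1964), 39–43.
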